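# The asymptotic expansion of all moments of quadratic L-functions over $\mathbb F_q(t)$, for large $q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diaconu and Twiss conjectured that the $r$-th moment of quadratic $L$-functions of conductor $X=q^D$ has an expansion with terms of size $X, X^{3/4}, X^{2/3},\dots,X^{1/2+1/2n},\dots$. We prove this expansion for every $r$ and any prescribed number of terms, when $q$ is fixed and exceeds an explicit bound. We also continue meromorphically the quadratic axiomatic multiple Dirichlet series of an arbitrary graph. The proof compares the intersection complex with a perverse sheaf attached to Lusztig's divided powers, whose cohomology is bounded by reduction modulo 2.

## 1. Introduction

Gorsky [Go] computed the $S_n$-equivariant Euler characteristics of the moduli spaces of $n$-pointed hyperelliptic curves. The arithmetic form of this problem replaces Euler characteristics by traces of Frobenius, which Bergström [Be] determined for $n\le7$. For curves with a marked Weierstrass point, the traces for all $n$ are encoded in moments of quadratic $L$-functions [BDPW, §1].

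Let $q$ be an odd prime power. For monic squarefree $f\in\mathbb F_q[t]$ let $L(s,\chi_f)=\sum_{m\text{ monic}}\left(\frac fm\right)|m|^{-s}$. Put $x_i=q^{1/2-s_i}$ and
$$M(D;x)=\sum_{\substack{f\text{ monic, squarefree}\\ \deg f=D}}\ \prod_{i=1}^rL(s_i,\chi_f).$$

**Conjecture** (Diaconu–Twiss [DT, Conjecture 1.2]). Let $r\ge4$, $N\ge1$ and $(N+1)^{-1}<\Theta<N^{-1}$. At the central point $x=(1,\dots,1)$ there are computable coefficients $Q_n$ such that
$$M(D;x)=\sum_{n=1}^NQ_n(D;x)\,q^{(\frac12+\frac1{2n})D}+O_{q,r,\Theta}\big(q^{(1+\Theta)D/2}\big).\tag{1.1}$$

### Previous results

- Florea [Fl] proved asymptotics for $r\le3$, and obtained the three leading coefficients of $Q_1$ for $r=4$.
- Diaconu [Di] exhibited the term of size $q^{3D/4}$ for $r=3$.
- Diaconu, Paşol and Popa [DPP] proved a weighted variant of (1.1) for $r=4$.
- For general $r$, the best result is that of Bergström–Diaconu–Petersen–Westerland [BDPW] together with Miller–Patzt–Petersen–Randal-Williams [MPPRW]. For odd $D$ they obtain the main term predicted in [CFKRS, AK], with error $O(2^{(r+1)D}q^{67D/68})$. This is an asymptotic formula when $q>2^{68(r+1)}$.

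### New results

Let $\Gamma$ be a finite simple graph with vertex set $I$. Let $\mathfrak n$ be the positive part of its Kac–Moody algebra, with simple roots $\alpha_i$, and put
$$\Delta(x)=\prod_{\beta>0}(1-qx^{2\beta})^{\operatorname{mult}\beta}.$$
The *star* is the graph with centre $0$ and leaves $1,\dots,r$. For the star, set $\kappa_n=\sum_{\beta_0=n}\operatorname{mult}\beta$, which is finite.

**Theorem 1.** *Let $r,N\ge1$ and $(N+1)^{-1}<\Theta<N^{-1}$. Then (1.1) holds for every odd prime power*
$$q>2^{(4r+2)/\Theta},$$
*uniformly for $|x_1|=\dots=|x_r|=1$. The coefficients are given by the residues (7.1) and satisfy $Q_n(D;x)=O(D^{\kappa_n})$. At the central point,*
$$Q_n=\sum_{\zeta^{2n}=1}\zeta^Dp_{n,\zeta}(D),$$
*where the $p_{n,\zeta}$ are polynomials of degree less than $\kappa_n$. For odd $D$, $Q_1$ is the main term of [CFKRS, AK].*

In particular, the CFKRS asymptotic holds for $q>2^{4r+2}$. For $q>2^{8r+4}$ its error is $O(D^{\kappa_2}q^{3D/4})$. The exponent $3/4$ is the conjectured one for $r\ge 3$, and it is sharp for $r=3$ by [Di].

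Theorem 1 comes from a continuation theorem valid for all odd $q$. Let $Z(x)$ be the quadratic axiomatic multiple Dirichlet series of $\Gamma$ [DP, Wh, Sa], recalled in §5. For the star, put
$$W(x)=\sum_{D\ge0}M(D;x_1,\dots,x_r)\,q^{-D/2}x_0^D .$$

**Theorem 2.** *Let $q$ be any odd prime power.*

*(a) For every $\Gamma$, the power series $\Delta Z$ converges absolutely for $\sum_i|x_i|<1$.*

*(b) For the star, $\Delta W$ converges absolutely when all $|x_i|<1$ and $2|x_0|<\prod_{i=1}^r(1-|x_i|)$.*

These regions do not depend on $q$, whereas the trivial region is $|x_i|<q^{-1/2}$. Continuation was known in finite type and in affine cases [Wh, DPP]. Sawin and Whitehead [SW] describe the general infinite case as a remaining challenge.

**What is not proved.** We do not obtain (1.1) for small $q$. Diaconu and Twiss also predict that only real roots give poles, and they derive conditional closed formulas for $Q_n$. Our denominator allows imaginary roots. For $n\ge2$ we prove neither those formulas nor that $Q_n\ne0$.

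### Method

The coefficients of $Z$ are traces on an intersection complex $K$. We enlarge $K$ to a perverse sheaf $T$ and prove two facts.

1. Passing from $K$ to $T$ multiplies $Z$ by a factor of $\Delta$.
2. The cohomology of $T$ is bounded by an exterior algebra with finitely many generators in each degree. It therefore lies close to the middle degree.

The dictionary between sheaves and algebras is due to Bezrukavnikov–Finkelberg–Schechtman [BFS] and Kapranov–Schechtman [KS], and was applied to multiple Dirichlet series in [SW]. Lemma 4 is a form of Lusztig's quantum Frobenius [Lu], whose sheaf version in finite type was studied by Gaitsgory [Ga]. The maps to polynomial rings in Lemma 3 are Feigin's homomorphisms modulo 2. The idea of sieving a multiple Dirichlet series to squarefree $f$ is taken from [Di, DT].

### Notation

Fix a prime $\ell\nmid q$ and identify $E=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Orient the edges of $\Gamma$, using $i\to0$ for the star. For $d\in\mathbb N^I$ write $|d|=\sum d_i$, and call $d$ *monochromatic* if it is a multiple of some $\alpha_i$. The symbol $\preceq$ denotes coefficientwise inequality.

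Let $h(x)$ be the Hilbert series of the algebra generated by the vertices, subject only to the commutation of nonadjacent vertices. Then
$$\operatorname{Hilb}U(\mathfrak n)\preceq h\preceq\Big(1-\sum_i x_i\Big)^{-1}.$$
For the star, $h=\big(\prod_{i\ge1}(1-x_i)-x_0\big)^{-1}$.

Call $\rho\in(0,1)^I$ *admissible* if $h(\rho)<\infty$. We use the submultiplicative norm $\|\sum c_dx^d\|_\rho=\sum|c_d|\rho^d$.

## 2. Two Hopf algebras

Put $\sigma_{ij}=-1$ if $i=j$ or $i\to j$, and $\sigma_{ij}=1$ otherwise. Extend $\sigma$ bimultiplicatively to $\mathbb Z^I$.

Let $\mathrm{Sh}_{\mathbb Z}$ be the free abelian group on words in $I$. The product $w*w'$ is the sum of the shuffles of $w$ and $w'$, with a factor $\sigma_{ij}$ whenever a letter $j$ of $w'$ precedes a letter $i$ of $w$. With deconcatenation $\delta$ as coproduct, this is an $\mathbb N^I$-graded Hopf algebra for the braiding $\sigma$.

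Write $i^a$ for the word consisting of $a$ copies of $i$. Define two subrings:

- $B_{\mathbb Z}$, generated by the letters;
- $H_{\mathbb Z}$, generated by all the words $i^a$.

Both are braided Hopf algebras, free of finite rank over $\mathbb Z$ in each degree. Let $B\subset H\subset\mathrm{Sh}$ be the extensions of scalars to $E$. Thus $B$ is the Nichols algebra.

We have $\operatorname{Hilb}H\preceq h$. Indeed, replacing $\sigma_{ii}$ by an indeterminate can only increase the ranks. After this replacement $H$ is generated by the letters, and nonadjacent letters commute.

For a connected graded coalgebra $A$, let $\operatorname{Cot}^\nu_d(A)$ be the degree $d$ part of the $\nu$-th cohomology of its cobar complex. This is $\operatorname{Ext}^\nu$ of the trivial module over the graded dual algebra.

**Lemma 3.** *For admissible $\rho$,*
$$\sum_{\nu,d}q^\nu\dim\operatorname{Cot}^\nu_d(H)\,\rho^d\le e^{qh(\rho)},\qquad \sum_{\nu,d}\dim\operatorname{Cot}^\nu_d(B)\,\rho^d<\infty .$$

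*Proof.* In each degree $d$ the integral cobar complexes are finite complexes of free $\mathbb Z$-modules of finite rank. So it suffices to bound their cohomology modulo 2.

Modulo 2 the braiding is trivial, so $H_2=H_{\mathbb Z}\otimes\mathbb F_2$ is an ordinary Hopf algebra. The words $i^a$, $a\ge0$, span a coalgebra $C_i$ with graded dual $\mathbb F_2[t]$. The multiplication maps $C_{i_1}\otimes\dots\otimes C_{i_k}\to H_2$ are coalgebra maps, and their images span $H_2$. Dually, $H_2^*$ embeds as an algebra in a product of polynomial rings $\mathbb F_2[t_1,\dots,t_k]$. Hence $H_2^*$ is commutative and reduced.

By Borel's theorem [MM, Theorem 7.11], a connected commutative graded Hopf algebra of finite type over $\mathbb F_2$ is a tensor product of algebras $\mathbb F_2[y]$ and $\mathbb F_2[y]/(y^{2^k})$. So $H_2^*$ is a polynomial ring. Choose $\mathbb N^I$-homogeneous generators. Their degrees $\gamma$ satisfy $\sum\rho^\gamma\le h(\rho)$. The Ext algebra is exterior, so the first sum is at most
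$$\prod_\gamma(1+q\rho^\gamma)\le e^{qh(\rho)}.$$

The Hopf algebra $B_{\mathbb Z}\otimes\mathbb F_2$ is generated by the letters, which are primitive. Its dual therefore embeds in the ordinary shuffle algebra over $\mathbb F_2$, where elements of positive degree square to zero. By Borel's theorem the dual is a tensor product of algebras $\mathbb F_2[y]/(y^2)$. The degrees $\gamma$ of its generators again satisfy $\sum\rho^\gamma\le h(\rho)$, and the second sum is at most $\prod_\gamma(1-\rho^\gamma)^{-1}<\infty$. ∎

**Lemma 4.** *There are integers $0\le m_\beta\le\operatorname{mult}\beta$ such that*
$$\operatorname{Hilb}H=\operatorname{Hilb}B\cdot\prod_{\beta>0}(1-x^{2\beta})^{-m_\beta}.$$

*Proof.* Let $z_i$ be the word $i^2$. Evaluating Gaussian binomial coefficients at $-1$ gives $i^{2a}=z_i^{*a}/a!$ and $i^{2a+1}=i*i^{2a}=i^{2a}*i$. So $H$ is generated by $B$ and the $z_i$. For distinct nonadjacent $i,j$, the words $i^a$ and $j^b$ commute.

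For adjacent $i,j$ and $\epsilon=\pm1$, put
$$R_\epsilon(a,b)=\sum_{s=0}^a(-1)^{s(s+1)/2}(\epsilon\sigma_{ij}^b)^s\ i^{a-s}*j^b*i^s .$$
Let $\partial_k$ delete a final letter $k$ and kill the words not ending in $k$. It satisfies
$$\partial_k(w*w')=w*\partial_kw'+\sigma(\alpha_k,\deg w')\,\partial_kw*w'.$$
Since $\sigma_{ij}\sigma_{ji}=-1$, this gives
$$\partial_iR_\epsilon(a,b)=(1-\epsilon)\sigma_{ij}^bR_{-\epsilon}(a-1,b),\qquad \partial_jR_\epsilon(a,b)=R_{-\epsilon}(a,b-1),$$
where terms with a negative argument are zero. By induction on $a+b$, we get $R_+(a,b)=0$ for $a>b$ and $R_-(a,b)=0$ for $a>b+1$.

The relation $R_+(2,1)=0$ says $[z_i,j]=\sigma_{ij}\,i*j*i$. Hence $[z_i,B^+]\subset B^+$, where $B^+$ is the augmentation ideal. So $B^+H$ is a two-sided ideal and a coideal. Let $\pi:H\to\bar H$ be the quotient map.

The algebra $\bar H$ is generated by the images of the $z_i$, which are primitive. It lives in degrees $2\mathbb N^I$, where the braiding is trivial. It is therefore the enveloping algebra of the Lie algebra generated by the $z_i$. In $\bar H$ the relation $R_+(4,2)=0$ becomes $\frac12[z_i,[z_i,z_j]]=0$. By the Serre presentation of $\mathfrak n$, this Lie algebra is a quotient of $\mathfrak n$ with degrees doubled. Let $m_\beta$ be its dimension in degree $2\beta$.

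A graded section of $\pi$ gives a surjective multiplication map $B\otimes\bar H\to H$. Its composite with $(1\otimes\pi)\delta$ sends $b\otimes c$ to $b\otimes c$ plus terms whose second factor has smaller degree. So the map is also injective. The Poincaré–Birkhoff–Witt theorem finishes the proof. ∎

## 3. Two perverse sheaves

Let $X_d\cong\mathbb A^{|d|}$ be the space of tuples $f=(f_i)$ of monic polynomials of degrees $d_i$. Its *origin* is $0=(t^{d_i})$. Its *diagonal* is the curve of tuples $((t-z)^{d_i})$. There are two affine open embeddings into $X_d$:

- $v$, of the locus where $\prod f_i$ is squarefree;
- $u$, of the locus where the $f_i$ are pairwise coprime.

Write $\operatorname{Res}(f,g)=\prod_{f(z)=0}g(z)$. On the squarefree locus, let $L_d$ be the quadratic Kummer sheaf of $\prod_{i\to j}\operatorname{Res}(f_i,f_j)$, shifted by $[|d|]$. Define
$$K_d=v_{!*}L_d,\qquad T_d=u_{!*}u^*v_*L_d .$$
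Then $K_d\subset T_d\subset v_*L_d$, and $T_d=v_*L_d$ for monochromatic $d$. These sheaves are equivariant under translation of the roots and under scaling of the roots by squares.

Because the diagonal is a curve, the support condition for intermediate extensions gives:

**(S)** The stalk $K_{d,0}$ lies in degrees $\le-2$ if $|d|\ge2$. The stalk $T_{d,0}$ lies in degrees $\le-2$ if $d$ is not monochromatic.

The multiplication map $(f,g)\mapsto fg$ is étale where $f$ and $g$ have no root in common. There the pullback of $T_{d+e}$ is
$$(T_d\boxtimes T_e)\otimes\mathcal M,\tag{3.1}$$
where $\mathcal M$ is the Kummer sheaf of $\prod_{i\to j}\operatorname{Res}(f_i,g_j)\operatorname{Res}(g_i,f_j)$. The same holds for $K$ and $v_*L$. Indeed, the functors involved commute with étale pullback, external products and lisse twists.

For a fixed tuple $g$, let $X_d^g\subset X_d$ be the affine open set of tuples having no root in common with $\prod g_i$. Let $\mathcal M_g$ be the restriction of $\mathcal M$ to it.

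**Proposition 5.** *Work over $\overline{\mathbb F}_q$, and let $\rho$ be admissible.*

*(a) The Euler characteristics of the stalks satisfy $\sum_d\chi(K_{d,0})x^d=1/\operatorname{Hilb}B$ and $\sum_d\chi(T_{d,0})x^d=1/\operatorname{Hilb}H$.*

*(b) If $b_d$ is the total dimension of the cohomology of $K_{d,0}$, then $\sum_d b_d\rho^d<\infty$.*

*(c) If $\prod g_i$ has $m$ distinct roots, then*
$$\sum_{\nu,d}q^\nu\dim H^\nu_c(X^g_d,T_d\otimes\mathcal M_g)\,\rho^d\le e^{qh(\rho)}h(\rho)^m .$$

*Proof.* **Step 1: the algebras over $\mathbb C$.** Kapranov and Schechtman [KS, §3.3 and Chapter 4] construct an equivalence between connected graded bialgebras $A$ in a braided category and factorizable systems of perverse sheaves $F_n$ on $\operatorname{Sym}^n\mathbb C$. We use the following properties.

1. The stalk of $F_n$ at $0$ is the degree $n$ part of the bar complex, with $H^{-\nu}=\operatorname{Tor}^A_\nu$. Dually, the costalk at $0$, which equals $R\Gamma_c(\operatorname{Sym}^n\mathbb C,F_n)$, is the degree $n$ part of the cobar complex.
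2. The shuffle algebra of $V$ corresponds to the $*$-extensions of the local systems $(V^{\otimes n}\otimes\mathrm{sgn})[n]$. Its Nichols subalgebra corresponds to their intermediate extensions.
3. The component $A_n$ is obtained from $F_n$ by an exact functor.
4. The complex $R\Gamma_c(\operatorname{Sym}^n\mathbb R,F_n)$ is concentrated in degree $0$. This is the dual of the purity of the real skeleton in [KS]: the $!$-restriction to $\operatorname{Sym}^n\mathbb R$ is a single sheaf, which is conic and so has no higher cohomology.

Apply this to $\mathbb Z^I$-graded spaces with braiding $\sigma$, taking $V$ to be the span of the letters. Push our sheaves forward along the finite maps $X_d\to\operatorname{Sym}^{|d|}\mathbb C$.

The degree $d$ part of $V^{\otimes|d|}\otimes\mathrm{sgn}$ is induced from a character of the coloured braid group. This character has value $-\sigma_{ii}=1$ on half twists of colour $i$, and value $\sigma_{ij}\sigma_{ji}$ on full twists of colours $i\neq j$. That is the monodromy of $L_d$. So $v_*L$ corresponds to $\mathrm{Sh}$, and $K$ corresponds to $B$.

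By (3.1) and property 3, $T$ corresponds to a subbialgebra $A\subset\mathrm{Sh}$. It equals $\mathrm{Sh}$ in monochromatic degrees. By (S) and property 1, $\operatorname{Tor}_1^A$ vanishes in all other degrees. So $A$ is generated by the words $i^a$, that is, $A=H$.

Now (a) follows from property 1. The stalk $K_{d,0}=R\Gamma(X_d,K_d)$ is dual to $R\Gamma_c(X_d,K_d)$, so (b) follows from Lemma 3.

**Step 2: punctures.** Draw disjoint parallel rays from the $m$ roots of $g$ to infinity. Their complement $\Omega$ is homeomorphic to $\mathbb C$. Stratify $X^g_d$ by the multidegrees of the roots lying in $\Omega$ and on each open ray.

Each stratum is a contractible product. By (3.1), the restriction of $T_d\otimes\mathcal M_g$ to it is an external product of sheaves $T$. The construction of $T$ is topological, so $\Omega$ contributes $\operatorname{Cot}^*(H)$, and each ray contributes the compactly supported cohomology of $T$ on real-rooted tuples.

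By property 4, the contribution of a ray lies in degree $0$. Real-rooted tuples have one $k$-cell for each ordered sequence of $k$ nonzero multiplicity vectors. By (a), the dimension series of a ray is therefore
$$\sum_{k\ge0}(-1)^k\Big(\frac1{\operatorname{Hilb}H}-1\Big)^k=\operatorname{Hilb}H\preceq h .$$
Excision, the Künneth formula and Lemma 3 give (c) over $\mathbb C$.

**Step 3: specialization.** Let $\mathcal O$ be the ring of Witt vectors of $\overline{\mathbb F}_q$, and identify an algebraic closure of its fraction field with $\mathbb C$. Lift the distinct roots of $g$ to $\mathcal O$. Let $\Psi$ be the nearby cycle functor. It is perverse exact and commutes with duality [Il, §4].

A decomposition $d=e_1+\dots+e_k$ into nonzero vectors defines a map $\iota$ from the space of $k$ distinct ordered points of $\mathbb A^1_{\mathcal O}$ to $X_d$. Call $\iota_!\mathcal L$ *basic* if $\mathcal L$ is the quadratic Kummer sheaf of a product of differences of coordinates.

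The ordered configuration spaces of the line and of the punctured line have smooth compactifications over $\mathcal O$ with relative normal crossings boundary. They are obtained by blowing up the boundary strata of $(\mathbb P^1)^k$. Our Kummer sheaves are tame, so their extensions by zero are locally acyclic [SGA7, XIII, 2.1.11]. By proper pushforward, $\Psi$ takes the generic fibre of a basic sheaf $F$ to its special fibre, and the natural maps
$$(\Psi F)_0\to F_0,\qquad u_!\Psi u^*F\to\Psi u_!u^*F,$$
$$R\Gamma_c(X^g_{d,\overline{\mathbb F}_q},\Psi F\otimes\mathcal M_g)\to R\Gamma_c(X^g_{d,\mathbb C},F\otimes\mathcal M_g)$$
are isomorphisms. For the second map, note that $u_!u^*F$ is either $F$ or $0$.

These maps are then isomorphisms on the thick subcategory generated by the basic sheaves over $\mathbb C$. This subcategory contains $v_*L_d$, $K_d$ and $T_d$. Indeed, each $\iota$ is finite étale onto a stratum over $\mathbb C$, and by (3.1) the cohomology sheaves pull back under $\iota$ to sums of Kummer sheaves.

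Up to shift, $v_!L_d$ is a summand of a basic sheaf, so $\Psi v_!L_d=v_!L_d$. Duality gives $\Psi v_*L_d=v_*L_d$. The sheaves $K_d$ and $T_d$ are the images in $v_*L_d$ of $v_!L_d$ and $u_!u^*v_*L_d$ respectively. By exactness, $\Psi K_d=K_d$ and $\Psi T_d=T_d$. So all the dimensions in (a)–(c) agree on the two fibres. ∎

## 4. The Frobenius structure of $T$

Let $k/\mathbb F_q$ be a finite extension and $f\in X_d(k)$. Let $a(f)$ and $\tau(f)$ be the traces of geometric Frobenius at $f$ on $K_d[-|d|]$ and $T_d[-|d|]$. Write $a_k(d)$ and $\tau_k(d)$ for their values at the origin.

For a prime $P$ of $k[t]$, let $k_P$ be its residue field and $e_P\in\mathbb N^I$ its multiplicity vector in $f$. Define $e(z)$ likewise for a geometric root $z$. Then
$$a(f)=\varepsilon(f)\prod_Pa_{k_P}(e_P),\qquad \tau(f)=\varepsilon(f)\prod_P\tau_{k_P}(e_P),\tag{4.1}$$
where $\varepsilon(f)=\pm1$ is the quadratic character of
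$$\prod_{z\ne z'}\ \prod_{i\to j}(z-z')^{e(z)_i\,e(z')_j}\in k^\times .$$
To see this, apply (3.1) to the decomposition of $f$ into its geometric roots. Frobenius permutes cyclically the factors belonging to $P$. Its trace on their tensor product is the trace of its $(\deg P)$-th power on one factor.

Note that $\varepsilon(f)$ does not change when the $f_i$ are multiplied by squares.

Let $\mathcal B$ be a set with a degree map $b\mapsto\beta_b$, having $m_\beta$ elements of degree $\beta$. Let $\Lambda_n$ be the sign part of the pushforward of $E$ along $\mathbb A^n\to\operatorname{Sym}^n\mathbb A^1$. The trace function of $\Lambda_n[n]$ is the Möbius function $\mu$.

For each $\mathbf n=(n_b)$ with $d'=d-2\sum n_b\beta_b\in\mathbb N^I$, there is a finite map
$$\varphi:X_{d'}\times\prod_b\operatorname{Sym}^{n_b}\mathbb A^1\to X_d,\qquad (f',(g_b))\mapsto\Big(f'_i\prod_bg_b^{2\beta_{b,i}}\Big)_i .$$
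Put
$$C_{d,\mathbf n}=\varphi_*\Big(K_{d'}\boxtimes\mathop{\boxtimes}_b\Lambda_{n_b}[n_b](-n_b|\beta_b|)\Big).$$
This perverse sheaf is pure, hence geometrically semisimple [BBD, §5.3]. It is a finite pushforward of an intermediate extension, so all its constituents have support of dimension $|d'|+\sum n_b$.

**Proposition 6.** *In the Grothendieck group of perverse sheaves over $\mathbb F_q$, we have $[T_d]=\sum_{\mathbf n}[C_{d,\mathbf n}]$. In particular,*
$$\sum_e\tau_k(e)y^e=\Big(\sum_ea_k(e)y^e\Big)\prod_\beta\big(1-|k|^{|\beta|}y^{2\beta}\big)^{m_\beta}.\tag{4.2}$$

*Proof.* The coefficient of $y^d$ in (4.2) is obtained by taking traces at the origin in the first assertion. We induct on $|d|$. The cases $|d|\le1$ are trivial, so let $|d|\ge2$.

*Off the diagonal.* Multiplied by $(-1)^{|d|}$, the trace of $\sum_{\mathbf n}[C_{d,\mathbf n}]$ at $f$ is
$$\sum_{\mathbf n}\ \sum_{\varphi(f',(g_b))=f}a(f')\prod_b\mu(g_b)|g_b|^{|\beta_b|}.$$
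Since $\varepsilon(f')=\varepsilon(f)$, this equals $\varepsilon(f)$ times the product over $P$ of the coefficient of $y^{e_P}$ on the right of (4.2) for $k_P$. If $f$ is off the diagonal, then all $|e_P|<|d|$. By induction and (4.1), the result is $\tau(f)$.

Trace functions over all finite extensions determine classes in the Grothendieck group [La, 1.1.2]. So the constituents of $T_d$ are those of the $C_{d,\mathbf n}$ with $|d'|+\sum n_b\ge2$, together with some supported on the diagonal. By translation equivariance, the sum of the latter is a constant sheaf $V_d[1]$ on the diagonal, for some Frobenius module $V_d$.

The remaining $C_{d,\mathbf n}$ are $m_{d/2}$ copies of $E(-|d|/2)[1]$ on the diagonal, where $m_{d/2}=0$ if $d/2$ is not a root. It remains to compare them with $V_d[1]$.

*The dimension of $V_d$.* The stalk of $C_{d,\mathbf n}$ at the origin is zero unless all $n_b\le1$. In that case it is
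$$K_{d',0}\Big[\sum n_b\Big]\Big(-\sum n_b|\beta_b|\Big).\tag{4.3}$$
By Proposition 5(a) and Lemma 4, the Euler characteristics of these stalks have generating series
$$\frac{\prod_\beta(1-x^{2\beta})^{m_\beta}}{\operatorname{Hilb}B}=\frac1{\operatorname{Hilb}H}=\sum_d\chi(T_{d,0})x^d .$$
Hence $\dim V_d=m_{d/2}$.

*The eigenvalues on $V_d$.* We may assume $d=2\beta$ with $\beta$ a root. If $\beta$ is simple, then $T_d=v_*E[2]$ and the discriminant locus is smooth, so $V_d=E(-1)$.

Otherwise $d$ is not monochromatic, and (S) gives $H^{-1}((T_d/K_d)_0)=0$. Consider the Frobenius-equivariant spectral sequence computing this stalk from a composition series of $T_d/K_d$.

If $d'\ne0$, then $|d'|\ge2$ because $d'\in2\mathbb N^I$. Since $\mathbf n\ne0$, the stalk (4.3) then lies in degrees $\le-3$. If $d'=0$, it lies in degree $-\sum n_b$ and has eigenvalue $q^{|\beta|}$. So the first page has the following shape:

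- it vanishes in total degrees $\ge0$;
- it equals $V_d$ in total degree $-1$;
- it has only the eigenvalue $q^{|\beta|}$ in total degree $-2$.

All of $V_d$ must be killed by differentials from degree $-2$. So all its eigenvalues equal $q^{|\beta|}$, as required. ∎

## 5. Twisted multiple Dirichlet series

Fix a tuple $g$ over $\mathbb F_q$, and let $\psi_g$ be the trace function of $\mathcal M_g$. For $f\in X_d^g(\mathbb F_q)$ we have $\varepsilon(fg)=\varepsilon(f)\varepsilon(g)\psi_g(f)$. Put
$$Z_g(x)=\sum_dq^{-|d|/2}x^d\sum_{f\in X_d^g(\mathbb F_q)}a(f)\psi_g(f).$$
For $g=(1,\dots,1)$ this is the axiomatic series $Z$ as constructed in [Sa], in our normalization. We write $P\mid g$ for $P\mid\prod g_i$.

**Proposition 7.** *For admissible $\rho$,*
$$\|\Delta Z_g\|_\rho\le e^{2qh(\rho)}\prod_{P\mid g}h(\rho)^{1+\deg P}.$$

*Proof.* We first claim that $H^\nu_c(X_d^g,T_d\otimes\mathcal M_g)$ has weights at most $|d|+2\nu$. By Proposition 6 and the geometric semisimplicity of $C_{d,\mathbf n}$, it suffices to prove this with $C_{d,\mathbf n}$ in place of $T_d$.

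Let $U$ be the affine line with the roots of $g$ removed. The $g_b$ occur in $\varphi$ with even exponents, so $\varphi^*\mathcal M_g$ comes from the first factor. The cohomology is therefore a direct summand of that of
$$R\Gamma_c(X_{d'}^g,K_{d'}\otimes\mathcal M_g)\otimes\big(R\Gamma_c(U,E)[1]\big)^{\otimes\sum n_b}\Big(-\sum n_b|\beta_b|\Big).$$

By Artin vanishing, the first factor lies in degrees $\nu'\ge0$. By Deligne's theorem its weights in degree $\nu'$ are at most $|d'|+\nu'\le|d'|+2\nu'$ [BBD, §§4.1, 5.1]. The complex $R\Gamma_c(U,E)[1]$ has weight $0$ in degree $0$ and weight $2$ in degree $1$. The Tate twist adds weight $|d|-|d'|$. This proves the claim.

Define $\widetilde Z_g$ like $Z_g$, with $\tau$ in place of $a$. By the trace formula and the claim, its coefficient of $x^d$ has absolute value at most $\sum_\nu q^\nu\dim H_c^\nu(X_d^g,T_d\otimes\mathcal M_g)$. Proposition 5(c) gives
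$$\|\widetilde Z_g\|_\rho\le e^{qh(\rho)}\prod_{P\mid g}h(\rho)^{\deg P}.$$

By (4.1) and (4.2),
$$\widetilde Z_g=Z_g\prod_\beta\prod_{P\nmid g}(1-x^{2\beta\deg P})^{m_\beta}.$$
Since $\prod_P(1-y^{\deg P})=1-qy$, we obtain
$$\Delta Z_g=\widetilde Z_g\cdot\prod_\beta(1-qx^{2\beta})^{\operatorname{mult}\beta-m_\beta}\cdot\prod_{P\mid g}\prod_\beta(1-x^{2\beta\deg P})^{m_\beta}.$$
The middle factor has norm at most $e^{qh(\rho)}$. The factor for each $P$ has norm at most $\prod_\beta(1+\rho^\beta)^{\operatorname{mult}\beta}\le h(\rho)$. ∎

Taking $g=(1,\dots,1)$ proves Theorem 2(a).

## 6. The squarefree sieve: proof of Theorem 2(b)

From now on $\Gamma$ is the star. The series $W$ is obtained from $Z$ by replacing $a(f)$ with
$$\mu(f_0)^2\prod_{i=1}^r\Big(\frac{f_0}{f_i}\Big)=\varepsilon(f)\prod_Pw(e_P).$$
Here $w(e)=1$ if $e_0=0$ or $e=\alpha_0$, and $w(e)=0$ otherwise.

Put $c_P(e)=w(e)-a_{k_P}(e)$. If $e_0=0$ or $e=\alpha_0$, then $K_e$ is a shifted constant sheaf, so $c_P(e)=0$. Otherwise $|e|\ge2$ and $w(e)=0$. As $K_e$ is pure of weight $|e|$, (S) gives
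$$|c_P(e)|\le b_e\,|P|^{|e|/2-1}.\tag{6.1}$$

Expand $\prod_P\big(a_{k_P}(e_P)+c_P(e_P)\big)$, and collect into a tuple $g$ the prime powers at which $c_P$ is chosen. This gives the identity of formal series
$$W=\sum_g\varepsilon(g)\Big(\prod_{P\mid g}c_P(e_P)\,|P|^{-|e_P|/2}x^{e_P\deg P}\Big)Z_g ,$$
where $e_P$ now denotes the multiplicity vector in $g$. By (6.1) and Proposition 7,
$$\|\Delta W\|_\rho\le e^{2qh(\rho)}\prod_P\Big(1+\frac{h(\rho)^{1+\deg P}}{|P|}\sum_{e_0\ge1}b_e\rho^{e\deg P}\Big).$$

For $\deg P=n$ the inner sum is at most $\rho_0^{n-1}\sum_eb_e\rho^e$, which is $O(\rho_0^n)$ by Proposition 5(b). There are at most $q^n$ primes of degree $n$. So the product converges when $\rho_0h(\rho)<1$, that is, when $2\rho_0<\prod_{i\ge1}(1-\rho_i)$. ∎

## 7. Proof of Theorem 1

### Continuation to the critical line

Let $W^+=W-\prod_{i\ge1}(1-\sqrt q\,x_i)^{-1}$ be the part of $W$ with $D\ge1$, and put $G=\Delta W^+$. Since $\Delta$ contains the factors $1-qx_i^2$, Theorem 2(b) also holds for $G$.

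For $\deg f=D\ge1$, the function $L(s_i,\chi_f)$ is a polynomial in $x_i$ of degree less than $D$. The roots with $\beta_0=0$ are $\alpha_1,\dots,\alpha_r$. Every other positive root satisfies $\beta_i\le\beta_0$, because its reflection in $\alpha_i$ is positive and has $i$-th coordinate $\beta_0-\beta_i$.

Hence every monomial $x^d$ in $G$ or $\Delta$ has $d_i\le d_0+2$. With $R=\max(1,|x_1|,\dots,|x_r|)$, such a monomial satisfies
$$|x^d|\le(2R)^{2r}\big((2R)^r|x_0|\big)^{d_0}\,2^{-d_1-\dots-d_r}.$$
Apply Theorem 2(b) with $\rho_1=\dots=\rho_r=\frac12$ and $\rho_0<2^{-r-1}$. The series $G$ and the product $\Delta$ converge absolutely and locally uniformly on
$$R^r|x_0|<2^{-2r-1}.$$
So $W^+=G/\Delta$ is meromorphic there.

### The expansion

Let $|x_1|=\dots=|x_r|=1$. The factors $1-qx_i^2$ with $i\ge1$ do not vanish. So the poles of $W^+$ in $x_0$ lie on the circles $|x_0|=q^{-1/2n}$, $n\ge1$. Exactly $\kappa_n$ factors of $\Delta$, counted with multiplicity, have zeros on the $n$-th circle.

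The hypothesis on $q$ says that $q^{-\Theta/2}<2^{-2r-1}$. In Cauchy's formula for the coefficient $q^{-D/2}M(D;x)$, move the contour out to $|x_0|=q^{-\Theta/2}$. On this circle $W^+$ is bounded uniformly in $x_1,\dots,x_r$. We obtain (1.1) with
$$Q_n(D;x)=-q^{-D/2n}\sum_{|\xi|=q^{-1/2n}}\ \operatorname*{res}_{x_0=\xi}\ \frac{G(x)}{\Delta(x)\,x_0^{D+1}} .\tag{7.1}$$
The coefficients of $G$ are finite character sums and all our bounds are effective, so (7.1) is computable to any accuracy.

Write (7.1) as the difference of the integrals over $|x_0|=q^{-1/2n}(1\pm c/D)$, for a small fixed $c>0$. On these circles each of the $\kappa_n$ factors is $\gg1/D$. So $Q_n$ is continuous in $x$ and is $O(D^{\kappa_n})$.

At the central point the poles are among the points $\zeta q^{-1/2n}$ with $\zeta^{2n}=1$, and have order at most $\kappa_n$. This gives the stated form of $Q_n$.

### The first term

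The limits
$$\mathcal A_\pm(x)=\lim_{x_0\to\pm q^{-1/2}}(1\mp\sqrt q\,x_0)\,W^+$$
are meromorphic near the closed unit polydisc in $(x_1,\dots,x_r)$. For small $x_i$ there are no other poles with $|x_0|\le q^{-1/2}$, so
$$q^{-D}M(D;x)=\mathcal A_++(-1)^D\mathcal A_-+o(1).$$

For such $x_i$ the Dirichlet series converge absolutely. Squarefree polynomials equidistribute in invertible residue classes, so $q^{-D}\sum_f\left(\frac fm\right)\to0$ unless $m$ is a square. For a square $m$ the limit is $(1-q^{-1})\prod_{P\mid m}(1+|P|^{-1})^{-1}$. Hence $\mathcal A_-=0$, and $\mathcal A_+$ is the continuation of
$$\mathcal A(x)=(1-q^{-1})\sum_{m_1\cdots m_r=\square}\ \prod_{P\mid m_1\cdots m_r}(1+|P|^{-1})^{-1}\prod_i|m_i|^{-s_i}.$$

The roots with $\beta_0=1$ are $\alpha_0+\sum_{i\in J}\alpha_i$ for $J\subset\{1,\dots,r\}$, each of multiplicity one. Put $x_J=\prod_{i\in J}x_i$, and take $x$ on the unit torus with the $x_J^2$ distinct. For odd $D$, (7.1) gives $Q_1=\sum_J\mathcal A_J(x)\,x_J^{D-1}$, with $\mathcal A_J$ independent of $D$ and $\mathcal A_\emptyset=\mathcal A$.

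Let $x^{(J)}$ be obtained from $x$ by inverting the coordinates in $J$. For odd $D$ the functional equation of $L(s,\chi_f)$ gives $M(D;x)=x_J^{D-1}M(D;x^{(J)})$. Comparing the leading terms of the two expansions gives $\mathcal A_J(x)=\mathcal A(x^{(J)})$. Therefore
$$Q_1(D;x)=\sum_J\mathcal A(x^{(J)})\,x_J^{D-1}.$$
This is the prediction of [CFKRS, AK], and it extends to the whole torus by continuity. ∎
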